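\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3.2cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\S{\Sigma}
\def\p{\partial}
\def\t{\times}
\def\sm{\setminus}
\def\sb{\subset}
\def\topc{\mathrm{top}}
\def\ss{\mathfrak{s}}
\def\AAm{\mathcal{A}_M}
\def\AAp{\mathcal{A}_{pl}}

\title[Seifert surfaces up to Hopf plumbing]{Seifert surfaces up to Hopf plumbing and the multiplicativity of top coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the incompressible Seifert surfaces of non-split links in $S^3$ up to plumbing and deplumbing of Hopf bands. The complete invariant is a canonical sutured submanifold of $S^3$ together with a relative $\mathrm{Spin}^c$ structure on its exterior. The case of fibre surfaces is Harer's conjecture, proved by Giroux and Goodman. We derive a corresponding classification of links, and we show that positive Hopf bands turn every Murasugi sum into a connected sum. Hence Murasugi-sum multiplicativity, for the top coefficient of the Links-Gould invariant or any similar invariant, reduces to connected sums and Hopf bands.
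\end{abstract}

\maketitle

\section{Introduction}

The $p$-degree of the Links-Gould invariant $LG(L;q,p)$ gives a lower bound for the Seifert genus of $L$ \cite{KT}, and the coefficient at which this bound would be attained is a Laurent polynomial $\topc(L)\in\Z[q^{\pm1}]$. L\'opez Neumann and van der Veen showed that $\topc(L)$ is multiplicative under plumbing and is a unit for fibred links \cite{LNV1}. With Anghel, they then extended multiplicativity to all Murasugi sums \cite{ALV}. Another proof has been announced by Ballinger (see the introduction of \cite{CHKT}), and parallel theorems hold for the ADO invariants \cite{LNV2} and for extremal knot Floer homology \cite{CHS}.
\medskip

Each of these theorems is proved with tools specific to its invariant. But the invariants share a topological feature: plumbing a Hopf band only multiplies them by a unit or shifts a grading. They are therefore invariants of whatever remains of a link once Hopf bands are disregarded. For fibred links nothing remains, as conjectured by Harer \cite{Harer} and proved by Giroux and Goodman \cite{GG}. In this paper we determine what remains in general.
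\medskip

Two Seifert surfaces are {\em Hopf equivalent} if they are related by isotopies and by plumbing and deplumbing Hopf bands of either sign. Our main result is:

\begin{Theorem}
\label{thm: surfaces}
Two incompressible Seifert surfaces of non-split links are Hopf equivalent if and only if their marked reduced cores are isotopic in $S^3$. In that case they become isotopic after plumbing Hopf bands to each. Every marked sutured submanifold of $S^3$ which is incompressible and reduced is the marked reduced core of such a surface.
\end{Theorem}

The terms are defined in Sections \ref{sec: sutured} and \ref{sec: core}; here is their meaning. A {\em core} of $\S$ is obtained by cutting the complement of $\S$ along product discs. Cutting as far as possible gives the {\em reduced core} $W$, which is a ball exactly when $\S$ is a fibre surface. We regard $W$ as a submanifold of $S^3$ and forget the link. The {\em marking} is the class of a vector field on the exterior of $W$ which is transverse to $\S$. The possible markings of $W$ form a torsor over $H^1(W;\Z)$.
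\medskip

A link can have many genus-minimizing surfaces. As in \cite{CHS,ALV}, a Murasugi sum of {\em links} is the boundary of a Murasugi sum of any genus-minimizing surfaces for them, and we use the same convention for plumbing. Two links are {\em Hopf equivalent} if they are related by Hopf plumbings and deplumbings in this sense. This freedom makes the polygon of a Murasugi sum irrelevant.

\begin{Theorem}
\label{thm: Murasugi}
Let $L$ be a Murasugi sum of $L_1$ and $L_2$ along a $2n$-gon. There is a sequence of links $L=L^0,L^1,\dots,L^k$ with $k\leq n(n-1)/2$ such that $L^k$ is a connected sum of $L_1$ and $L_2$, and such that $L^{j-1}$ and $L^j$ become isotopic after plumbing one positive Hopf band to each.
\end{Theorem}

For links in general, the only additional relation comes from cutting along {\em horizontal surfaces} (Subsection \ref{subs: horizontal}).

\begin{Theorem}
\label{thm: links}
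Taking a marked core of a genus-minimizing surface gives a bijection between
\begin{enumerate}
\item[(i)] Hopf equivalence classes of non-split links, and
\item[(ii)] taut marked sutured submanifolds of $S^3$, modulo isotopy and cutting along product discs and horizontal surfaces.
\end{enumerate}
\end{Theorem}

We now return to top coefficients. Let $H_+$ be the positive Hopf link.

\begin{Corollary}
\label{cor: multiplicative}
Let $\varphi$ be a link invariant with values in a commutative monoid, with $\varphi(H_+)$ invertible. If $\varphi$ is multiplicative under connected sum and under plumbing of a positive Hopf band, then it is multiplicative under all Murasugi sums.
\end{Corollary}

Thus the main theorem of \cite{ALV} is a formal consequence of the plumbing theorem of \cite{LNV1}. Theorem \ref{thm: links} also gives many coincidences that do not presuppose any Murasugi decomposition: up to units, $\topc(L)$ depends only on the class of $L$ in (ii).
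\medskip

Let $A_n$ be the unknotted annulus with $n\neq0$ full twists. Let $\AAp$ be the class of links obtained from the unknot by plumbing and deplumbing such annuli, one at a time. Let $\AAm$ be the smallest class that contains all $\p A_n$ and is closed under Murasugi summing and desumming of its members. It is left open in \cite{ALV} whether Murasugi sums give more links than plumbing. With the above convention, in which the genus-minimizing surface may be changed between steps, they do not.

\begin{Corollary}
\label{cor: classes}
$\AAm=\AAp$.
\end{Corollary}

Some comments on the scope of these results are in order. Theorem \ref{thm: surfaces} gives a canonical representative of each class, while Theorem \ref{thm: links} gives a complete set of moves, and we do not claim a normal form for all links. There is one when the genus-minimizing surface is unique: this property is preserved by Hopf plumbing and deplumbing \cite{Kobayashi}, so Theorem \ref{thm: surfaces} classifies such links. Our results do not address whether the colored Links-Gould invariants detect the genus \cite{GLN}.
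\medskip

The proof of Theorem \ref{thm: surfaces} follows the strategy of Giroux and Goodman, with open books replaced by the partial open books of Honda, Kazez and Mati\'c \cite{HKM}. Theorem \ref{thm: Murasugi} and the two corollaries use no contact geometry. They rest on removing an intersection point by a Dehn twist over a new handle, a device close to the one used by Licata and V\'ertesi to sort foliated open books \cite{LV}. Discarding {\em all} product pieces of a link complement leads to the guts studied by Agol and Zhang \cite{AZ}. A core may retain product pieces which do not reach the link.

\subsection{Plan of the paper} Section \ref{sec: sutured} recalls sutured manifolds and describes Murasugi sums through their complements. Section \ref{sec: core} constructs the marked core. Theorem \ref{thm: surfaces} is proved in Section \ref{sec: main}, and the results on links in Section \ref{sec: links}. Readers interested only in multiplicativity can go from Section \ref{sec: sutured} directly to Subsections \ref{subs: crossing}--\ref{subs: corollaries}.

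\section{Sutured manifolds and Murasugi sums}
\label{sec: sutured}

\subsection{Sutured manifolds} Links are oriented. A {\em Seifert surface} is a compact oriented surface $\S\sb S^3$ without closed components; it may be disconnected. It is {\em genus-minimizing} if it maximizes $\chi(\S)$ for its boundary.
\medskip

A {\em sutured manifold} is a compact oriented 3-manifold $W$ without closed components, with a decomposition
$$\p W=R_-\cup(\gamma\t[0,1])\cup R_+ .$$
Here $\gamma$ is a union of circles meeting every component of $\p W$, and $\p R_-=\gamma\t\{0\}$, $\p R_+=\gamma\t\{1\}$. We picture $R_-$ as the bottom, $R_+$ as the top and $\gamma\t[0,1]$ as vertical. The simplest example is a product $F\t[0,1]$, called a {\em product ball} if $F$ is a disc. We call $W$ {\em incompressible} if it is irreducible and $R_\pm$ are incompressible. It is {\em taut} if, in addition, $R_\pm$ minimize the Thurston norm in $H_2(W,\gamma\t[0,1])$.

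A {\em product disc} is a properly embedded disc which meets $\gamma\t[0,1]$ in two vertical arcs. Cutting along it gives a new sutured manifold, and the inverse operation is attaching a {\em product handle}. The {\em complement} of a Seifert surface $\S$ is the connected sutured manifold $M(\S)=\overline{S^3\sm(\S\t[-1,1])}$, whose top and bottom are copies of $\S$.
\medskip

We use the following standard facts \cite{Gabai1,Gabai2,Scharlemann}.
\begin{enumerate}
\item[(F1)] If $W'$ is obtained by cutting $W$ along a product disc, then $W'$ is incompressible (resp.\ taut) if and only if $W$ is.
\item[(F2)] $M(\S)$ is incompressible (resp.\ taut) if and only if $\p\S$ is non-split and $\S$ is incompressible (resp.\ genus-minimizing).
\item[(F3)] A Murasugi sum is genus-minimizing if and only if both summands are.
\end{enumerate}

\subsection{Layers} Let $F$ be a compact oriented surface without closed components. An {\em $F$-layer} is a sutured manifold $N$ whose top and bottom are identified with $F$, compatibly with the vertical annuli. We write $NN'$ for the layer obtained by placing $N'$ on top of $N$.

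The {\em closure} of $N$ is obtained by gluing top to bottom and collapsing each vertical circle over $\p F$ to a point. It is a closed 3-manifold containing a copy of $F$ with complement $N$. For instance, the closure of $M(\S)$ is $(S^3,\S)$. The closures of $NN'$ and $N'N$ are the same manifold with the same link, but the two Seifert surfaces may differ. They are isotopic if $N'$ is a product.
\medskip

A diffeomorphism $f$ of $F$ fixing $\p F$ gives a product layer $C_f$, in which the point $z$ of the bottom lies below the point $f(z)$ of the top. If $N$ is a $G$-layer and $\iota:G\to F$ is an orientation-preserving embedding, we push $\iota(G)$ into the interior of $F$ and define the $F$-layer
$$N^\iota=N\cup\big(\overline{F\sm\iota(G)}\t[0,1]\big).$$
It depends only on the isotopy class of $\iota$, and
\begin{equation}
\label{eq: commutation}
N^\iota C_f=C_fN^{f\iota}.
\end{equation}

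\subsection{Murasugi sums} For $i=1,2$, let $D_i$ be a disc in a Seifert surface $\S_i$, cut off by disjoint proper arcs. We call these arcs the {\em legs} of $\S_i$. Identify $D_1$ and $D_2$ with one disc $D$, preserving orientations, so that all legs are disjoint. We get a surface $F=\S_1\cup_D\S_2$ and inclusions $\iota_i:\S_i\to F$. Once the legs of each $\S_i$ are given, $F$ is determined by the way the two families are interleaved around $\p D$. We call this interleaving the {\em shuffle}.

Placing $\S_1$ and $\S_2$ on opposite sides of a sphere containing $D$ embeds $F$ in $S^3$ as a {\em Murasugi sum}. The usual sum along a $2n$-gon has $n$ legs of each kind, which alternate. If the legs of $\S_1$ are consecutive, then $F$ is a boundary connected sum $\S_1\natural\S_2$.

The next lemma is the familiar description of the monodromy of a Murasugi sum \cite{Stallings}. We recall the proof, since it does not use fibredness.

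\begin{lemma}
\label{lem: sum}
Let $N_i=M(\S_i)$. The closures of $N_1^{\iota_1}N_2^{\iota_2}$ and $N_2^{\iota_2}N_1^{\iota_1}$ are the two Murasugi sums given by the shuffle, one for each choice of sides. In particular, these two surfaces bound the same link.
\end{lemma}

\begin{proof}
After merging consecutive legs of the same kind and shrinking the gaps between legs to points, $D$ is a polygon. Let $\p_iD$ be the union of the legs of $\S_i$. Consider, in the closure, the two copies of $D$ between the layers, together with $\p_2D\t[0,1]$ in the layer $N_1^{\iota_1}$ and $\p_1D\t[0,1]$ in the layer $N_2^{\iota_2}$. Their union is a sphere.

One side of this sphere consists of $N_1$ and the part $\overline{\S_1\sm D}\t[0,1]$ of the other layer. This is the closure of $N_1\cdot(\S_1\t[0,1])$ with the ball $D\t[0,1]$ removed. The other side has the same description with the indices exchanged. So the closure is $S^3$, and each of the two copies of $F$ is a Murasugi sum. They use the same sphere, with opposite choices of sides.
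\end{proof}

The complement of a Hopf band is a product layer given by a Dehn twist. So {\em Hopf plumbing} on $\S$ along a proper arc $a$ has the following description. Attach a band $h$ to $\S$ at the ends of $a$. Let $T$ be the Dehn twist along the union of $a$ and the core of $h$, and take the closure of
\begin{equation}
\label{eq: Hopf}
M(\S)^\iota C_{T^{\pm1}},
\end{equation}
where $\iota:\S\to\S\cup h$ is the inclusion. The two signs give the two Hopf bands, and the order of the layers does not matter. Conversely, every simple closed curve in $\S\cup h$ that runs once over $h$ arises from such an arc.

\section{The marked core}
\label{sec: core}

\subsection{Cores} A {\em core} of $\S$ is a sutured submanifold $W\sb S^3$ obtained by cutting $M(\S)$ along a family of disjoint product discs, possibly empty. Shrinking $W$ slightly, we can write
\begin{equation}
\label{eq: core}
M(\S)=W\cup(\Pi\t[0,1]),
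\end{equation}
where $\Pi\t[0,1]$ is a regular neighborhood of the discs and the vertical annuli of $M(\S)$. Conversely, a decomposition \eqref{eq: core} with $\p\S\sb\Pi$ and $W\neq\emptyset$ exhibits $W$ as a core as soon as every component of $\Pi$ meets $\p\S$ and $W$. Indeed, $\Pi$ can then be cut by arcs with ends on $\p\S$ into collars of its other boundary circles.

Cutting a core along a product disc gives a core. By \eqref{eq: Hopf}, $M(\S)$ is a core of any Hopf plumbing on $\S$.
\medskip

A sutured manifold is {\em reduced} if each product disc cuts off a product ball, and it either is a single product ball or has no product ball components.

\begin{lemma}
\label{lem: reduced}
If $M=M(\S)$ is incompressible, then $\S$ has a reduced core. It is unique up to an isotopy of $M$ which respects the vertical direction outside the core.
\end{lemma}

\begin{proof}
If the bottom arc of a product disc is inessential, then incompressibility of $R_+$ and irreducibility show that the disc cuts off a product ball. So cut $M$ along a maximal family of disjoint product discs whose bottom arcs are essential and pairwise non-parallel. Then reglue product balls to neighboring components for as long as possible. The result is reduced.

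If $M$ is a product, every reduced core is a product ball and there is nothing more to prove. Otherwise let $W,W'$ be reduced cores, with product parts $V=\Pi\t[0,1]$ and $V'$ as in \eqref{eq: core}. No component of $R_\pm(W)$ is a disc, since such a component would lie on a product ball. Hence the annuli $V\cap W$ are incompressible.

Isotope the discs defining $W'$ to meet these annuli minimally. The usual innermost disc and outermost arc arguments remove all circles of intersection, and all arcs with both ends on $R_-$ or both on $R_+$. What remains of the discs in $W$ consists of product discs of $W$. These cut off product balls, so they can be removed too. The discs now lie in $V$, where they can be made vertical. Thus we may assume $V'=\Pi'\t[0,1]$ with $\Pi'\sb\Pi$.

Let $Z$ be a component of $\overline{\Pi\sm\Pi'}$. It meets $\Pi'$, because each component of $\Pi$ meets $\p\S$. It is not a disc, because $W'$ has no product ball components. If $Z$ is not an annulus joining $\p\Pi'$ to $\p\Pi$, then it contains an essential arc with both ends on $\p\Pi'$. This arc is essential in $R_-(W')$, as $R_-(W)$ has no disc components. The vertical disc over it then contradicts that $W'$ is reduced. So $V\sm V'$ is a union of vertical collars, which gives the required isotopy.
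\end{proof}

\subsection{Markings} Let $W\sb S^3$ be a non-empty sutured submanifold with exterior $X=\overline{S^3\sm W}$. Consider the nowhere zero vector fields on $X$ which are {\em upward} along $\p W$: they point into $W$ on $R_-$, out of $W$ on $R_+$, and vertically up on $\gamma\t[0,1]$. A {\em marking} of $W$ is a class of such fields, up to homotopy and modification inside finitely many balls in the interior of $X$.

In other words, a marking is a relative $\mathrm{Spin}^c$ structure on $X$ \cite{Juhasz}. Markings exist when $\chi(R_+)=\chi(R_-)$ on the boundary of each component of $X$. They then form a torsor over $H^2(X,\p X;\Z)\cong H^1(W;\Z)$.
\medskip

An {\em open book on $X$} is a link $L$ in the interior of $X$ with a submersion $\theta:X\sm L\to S^1$. We require that $\theta$ is the angular coordinate near $L$, is locally constant on $R_\pm$, and increases in the upward direction along $\p W$. A level set disjoint from $W$ closes up to a Seifert surface of $L$, which we call a {\em full page}.

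Consider the fields $v$ which are upward along $\p W$, satisfy $d\theta(v)>0$ on $X\sm L$, and near $L$ are the sum of the rotation field and the positive tangent field of $L$. They form a non-empty convex set. So an open book determines a marking.

If $W$ is a core of $\S$, then \eqref{eq: core} shows that $X$ is the union of $\S\t[-1,1]$ and $\Pi\t[0,1]$. The horizontal surfaces in these two products form an open book on $X$ with full page $\S$. We call $W$ with the resulting marking a {\em marked core} of $\S$. By Lemma \ref{lem: reduced}, the marked reduced core is well defined up to isotopy when $M(\S)$ is incompressible.

\begin{lemma}
\label{lem: invariance}
Given an open book on $X$, plumb a Hopf band to a full page. The resulting surface is a full page of an open book on $X$ with the same marking. In particular, a marked core of $\S$ is a marked core of every Hopf plumbing on $\S$.
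\end{lemma}

\begin{proof}
Use the proof of Lemma \ref{lem: sum} with $\S_2$ a Hopf band. The plumbing removes a ball $D\t[0,1]$ around the plumbing arc, which is disjoint from $W$, and replaces it by a ball taken from the open book of the Hopf link. Outside a slightly larger ball the map $\theta$ is unchanged. So the vector field need only be changed inside a ball.
\end{proof}

\section{Proof of the main theorem}
\label{sec: main}

The proof of Theorem \ref{thm: surfaces} has the following structure.
\begin{enumerate}
\item A surface with core $W$ is the page of a partial open book on the exterior of $W$. It therefore gives a contact structure there, which represents the marking.
\item If two markings agree, negative Hopf bands make the two contact structures overtwisted and homotopic, hence isotopic.
\item Positive Hopf bands then make the two pages isotopic.
\end{enumerate}

\subsection{Results from contact topology} Let $W$ and $X$ be as above. All contact structures on $X$ are positive and cooriented, and have convex boundary with dividing set $\gamma$. We identify this boundary condition with the sutured one in the usual way \cite[Section 4]{CGHH}. A contact structure then determines a marking, through a positively transverse vector field.

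A {\em partial open book} on $X$ is a decomposition of $X$ into a thickened page $\S\t[-1,1]$ and product handles \cite{HKM,EO}. Adding these handles to $W$ gives $M(\S)$. So a partial open book on $X$ is the same thing as a Seifert surface $\S$ with core $W$, and its positive stabilizations are the positive Hopf plumbings \eqref{eq: Hopf}. Each component of $X$ contains exactly one component of $\S$, since each handle is glued to $\S\t[-1,1]$ along a single annulus.

\begin{theorem}[Relative Giroux correspondence \cite{HKM}; see also \cite{EO,BHH}]
\label{thm: Giroux}
A partial open book on $X$ supports a contact structure, unique up to isotopy. Every contact structure on $X$ is supported by a partial open book. Two partial open books which support isotopic contact structures become isotopic after positive stabilizations.
\end{theorem}

Let $\xi_\S$ be the contact structure supported by $\S$. On the thickened page and on the handles it is the standard vertically invariant structure, whose Reeb field is vertical away from the rounded corners along $\p\S$. Hence $\xi_\S$ represents the marking that $\S$ induces on $W$.

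\begin{theorem}[Eliashberg \cite{Eliashberg}; see also \cite{BEM}]
\label{thm: Eliashberg}
Let $Y$ be a compact connected oriented 3-manifold. A plane field on $Y$ which is contact near $\p Y$ is homotopic relative to $\p Y$ to an overtwisted contact structure. Two overtwisted contact structures which agree near $\p Y$ and are homotopic relative to $\p Y$ as plane fields are isotopic.
\end{theorem}

Finally, let $\xi_-$ be the contact structure on $S^3$ supported by the negative Hopf band $B_-$. It is overtwisted, and its homotopy class differs from that of the standard structure by a generator of $\pi_3(S^2)$ \cite{GG}. A boundary connected sum of pages supports the contact connected sum \cite{Torisu}; this is a local statement near the summing sphere, so it applies to partial open books. Thus
\begin{equation}
\label{eq: negative}
\xi_{\S\natural B_-}=\xi_\S\,\#\,\xi_- .
\end{equation}

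\subsection{The main proposition} We do not assume here that the cores are reduced.

\begin{proposition}
\label{prop: main}
Let $(W,\ss)$ be a marked sutured submanifold of $S^3$.
\begin{enumerate}
\item[(a)] It is a marked core of some Seifert surface.
\item[(b)] Any two Seifert surfaces with marked core $(W,\ss)$ become isotopic after plumbing Hopf bands to each.
\end{enumerate}
\end{proposition}

\begin{proof}
All constructions below take place in one component of $X$ at a time, so we write the proof as if $X$ were connected.

For (a), choose a plane field representing $\ss$ which near $\p X$ is a contact structure with dividing set $\gamma$. By Theorem \ref{thm: Eliashberg} it is homotopic relative to $\p X$ to a contact structure. By Theorem \ref{thm: Giroux} this is $\xi_\S$ for some $\S$ with core $W$, and $\S$ induces the marking $\ss$.

For (b), let $\S,\S'$ be two such surfaces. Since $\xi_\S$ and $\xi_{\S'}$ have the same dividing set, we may assume that they agree near $\p X$.
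\medskip

\textbf{Step 1: Make the plane fields homotopic.} Both contact structures represent $\ss$. As $X$ is connected, they are homotopic relative to $\p X$ outside a single ball, so their homotopy classes differ by the action of an element of $\pi_3(S^2)\cong\Z$. By \eqref{eq: negative}, a boundary connected sum with $B_-$ acts by a generator. Hence there are $m,m'\geq1$ such that the surfaces
$$\S_1=\S\,\natural\, mB_-,\qquad \S_1'=\S'\,\natural\, m'B_-$$
support homotopic plane fields.
\medskip

\textbf{Step 2: Make the contact structures isotopic.} Since $m,m'\geq1$, both $\xi_{\S_1}$ and $\xi_{\S'_1}$ are overtwisted. By Theorem \ref{thm: Eliashberg} they are isotopic.
\medskip

\textbf{Step 3: Make the pages isotopic.} By Theorem \ref{thm: Giroux}, the surfaces $\S_1$ and $\S_1'$ become isotopic in $X$ after positive Hopf plumbings. This isotopy extends to $S^3$. A boundary connected sum with $B_-$ is itself a Hopf plumbing, so (b) follows.
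\end{proof}

\subsection{Proof of Theorem \ref{thm: surfaces}} By (F1), (F2) and \eqref{eq: Hopf}, Hopf plumbing and deplumbing preserve the class of incompressible surfaces with non-split boundary. By Lemmas \ref{lem: reduced} and \ref{lem: invariance}, they preserve the marked reduced core. Conversely, if two marked reduced cores are isotopic, we may assume they are equal and apply Proposition \ref{prop: main}(b).

Finally, let $(W,\ss)$ be incompressible and reduced. Proposition \ref{prop: main}(a) gives a surface $\S$ with this marked core. By (F1) and (F2), $\S$ is incompressible and $\p\S$ is non-split. \qed

\begin{remark}
The marking cannot be omitted. For $|n|\geq2$ the reduced core of $A_n$ is an unknotted solid torus with two sutures, and its markings form a torsor over $\Z$. The diffeomorphisms of $S^3$ which preserve this sutured solid torus fall into finitely many isotopy classes. So infinitely many Hopf equivalence classes of surfaces share this core, and exactly one of them contains $A_n$.
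\end{remark}

\section{Links and Murasugi sums}
\label{sec: links}

\subsection{Removing a crossing}
\label{subs: crossing}
Let $Q=[0,3]\t[0,1]$ be a rectangle in a surface $F$, with its two sides $\{0,3\}\t[0,1]$ on $\p F$. Attach the band $h=[3,4]\t[0,1]$ to these sides, and set $F^+=F\cup h$. Then $Q\cup h$ is the annulus $(\R/4\Z)\t[0,1]$. The map $T(u,t)=(u-4t,t)$ is a Dehn twist along its core, which runs once over $h$. The arcs
$$x=\{u=1+t\},\qquad y=\{u=2-t\}$$
cross once in $Q$.

\begin{lemma}
\label{lem: crossing}
The arcs $T(x)$ and $y$ are disjoint, and so are $x$ and $T^{-1}(y)$. In both cases they cut the annulus into two rectangles, each of which meets $\p F^+$.
\end{lemma}

\begin{proof}
The arc $T(x)$ is $\{u=1-3t\}$. Its $u$-coordinate differs from that of $y$ by $1+2t\in[1,3]$, which is not in $4\Z$. The two rectangles are
\begin{equation}
\label{eq: rectangles}
Z_1=\{1-3t\leq u\leq 2-t\},\qquad Z_2=\{2-t\leq u\leq 5-3t\}.
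\end{equation}
The first contains the boundary arc $[3,4]\t\{1\}$, and the second contains $[3,4]\t\{0\}$. The other case follows by the reflection $u\mapsto3-u$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: Murasugi}} Let $F=\S_1\cup_D\S_2$ with $\S_1,\S_2$ genus-minimizing, and put $N_i=M(\S_i)$. By Lemma \ref{lem: sum}, each shuffle determines a link. At most $n(n-1)/2$ exchanges of adjacent legs turn the alternating shuffle into one whose link is a connected sum. So it suffices to treat a single exchange, of a leg of $\S_1$ with an adjacent leg of $\S_2$.

Write $D=D_0\cup Q$, where $Q$ is a rectangle as above which meets $D_0$ in $[0,3]\t\{0\}$. We choose it so that the two legs are small intervals around $(2,1)$ and $(1,1)$ respectively, and the rest of $[0,3]\t\{1\}$ lies on $\p F$. Isotope $\iota_1$ and $\iota_2$ so that their images both contain $D_0$ and meet $Q$ in thin strips around $x$ and $y$ respectively. Now regard them as embeddings in $F^+$.

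By Lemma \ref{lem: crossing}, the images of $T\iota_1$ and $\iota_2$ intersect exactly in $D_0$. Their two strips leave $D_0$ at $(1,0)$ and $(2,0)$ respectively, which is the opposite of the original order. So their union
$$F'=T\iota_1(\S_1)\cup\iota_2(\S_2)$$
is the surface given by the exchanged shuffle.

The rest of $F^+$ consists of the rectangles \eqref{eq: rectangles}. The rectangle $Z_1$ meets $F'$ along three sides, so it is only a boundary collar. The rectangle $Z_2$ is a band, and the core of the annulus runs over it once. Thus $F^+$ is obtained from each of $F$ and $F'$ by attaching one band, and in both cases $T$ is a twist along a curve which runs once over that band.

By \eqref{eq: commutation}, we have the equality of $F^+$-layers
$$N_1^{\iota_1}\,C_T\,N_2^{\iota_2}=C_T\,N_1^{T\iota_1}N_2^{\iota_2}.$$
The left side is a cyclic permutation of $N_2^{\iota_2}N_1^{\iota_1}C_T$. By Lemma \ref{lem: sum} and \eqref{eq: Hopf}, its link is obtained by plumbing a Hopf band to a Murasugi sum with the original shuffle. The link of the right side is obtained by plumbing a Hopf band of the same sign to a Murasugi sum with the exchanged shuffle. All these surfaces are genus-minimizing by (F3).

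The same argument applies to
$$N_2^{\iota_2}\,C_{T^{-1}}\,N_1^{\iota_1}=C_{T^{-1}}\,N_2^{T^{-1}\iota_2}N_1^{\iota_1},$$
and gives the same conclusion with the opposite Hopf band. One of the two bands is positive. \qed

\subsection{Proof of the corollaries}
\label{subs: corollaries}
In the notation of Theorem \ref{thm: Murasugi}, the hypothesis of Corollary \ref{cor: multiplicative} gives $\varphi(L^{j-1})\varphi(H_+)=\varphi(L^j)\varphi(H_+)$ for all $j$. Therefore
$$\varphi(L)=\varphi(L^k)=\varphi(L_1)\varphi(L_2),$$
which proves Corollary \ref{cor: multiplicative}.
\medskip

For Corollary \ref{cor: classes}, the inclusion $\AAp\sb\AAm$ is clear. Write $L\approx L'$ if the two links are related by plumbing and deplumbing annuli $A_n$. Let $L$ be a Murasugi sum of $L_1$ and $L_2$, with $L_2\in\AAp$. Hopf bands are the annuli $A_{\pm1}$, so Theorem \ref{thm: Murasugi} gives $L\approx L_1\#L_2$.

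Any plumbing or deplumbing on $L_2$ can be carried out on $L_1\#L_2$. To do so, slide the summing point along its component away from the annulus, and use a boundary connected sum of genus-minimizing surfaces. Since $L_2$ can be reduced to the unknot by such moves, $L\approx L_1$. Hence $L\in\AAp$ if and only if $L_1\in\AAp$. So $\AAp$ is closed under Murasugi summing and desumming, and $\AAm\sb\AAp$. \qed

\subsection{Horizontal surfaces}
\label{subs: horizontal}
A {\em horizontal surface} in a taut sutured manifold $W$ is a properly embedded surface $F$ without closed components such that:
\begin{itemize}
\item $\p F=\gamma\t\{1/2\}$ and $\chi(F)=\chi(R_-)$;
\item $F$ divides $W$ into a lower part containing $R_-$ and an upper part containing $R_+$, and each component of $F$ meets both parts.
\end{itemize}
Cutting along $F$ gives the disjoint union of the two parts.

Suppose $W\sb S^3$ is marked. Cutting along a horizontal surface or a product disc adds a product region to the exterior, glued along vertical annuli. We extend the vector field vertically over this region, and so obtain a marking of the cut manifold. This is the operation meant in Theorem \ref{thm: links}.

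\begin{proposition}
\label{prop: horizontal}
Let $(W,\ss)$ be a taut marked core of $\S$, and let $(W',\ss')$ be obtained by cutting it along a horizontal surface. Then $(W',\ss')$ is a marked core of a genus-minimizing surface whose boundary is Hopf equivalent to $\p\S$. In particular, $W'$ is taut.
\end{proposition}

\begin{proof}
Extend the horizontal surface through the product handles. This gives a horizontal surface $\S'$ in $M(\S)$, which is a genus-minimizing surface for $\p\S$. Let $M_1$ be the part of $M(\S)$ below $\S'$ and $M_2$ the part above. Then $(W',\ss')$ is obtained from the marked manifold $M_1\sqcup M_2$ by cutting along product discs. So it is enough to treat $M_1\sqcup M_2$. Its exterior has an open book with full pages $\S$ and $\S'$.
\medskip

\textbf{Step 1: Shadows.} We will plumb Hopf bands repeatedly to the full page just below $M_2$, starting with $\S'$. By Lemma \ref{lem: invariance}, this changes neither $M_1\sqcup M_2$ nor its marking. By (F3), the pages remain genus-minimizing.

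At each stage, the top of $M_1$ can be carried up through the inserted twist layers to a subsurface of the current page. The bottom of $M_2$ is another subsurface. These two {\em shadows} are regular neighborhoods of graphs $\Gamma_1$ and $\Gamma_2$, which initially are spines of $\S'$. We may isotope each graph freely. By \eqref{eq: commutation}, a plumbing replaces $\Gamma_1$ by its image under the corresponding Dehn twist, and leaves $\Gamma_2$ fixed. We will make the graphs disjoint, working in each component of $\S'$ separately.
\medskip

\textbf{Step 2: Separate the graphs in the bands.} Write the component as a disc with bands, and let $D$ be a slightly smaller disc. Take each $\Gamma_i$ to have one vertex in $D$ and one edge through each band. Arrange that the two edges in each band cross exactly once there, and remove these crossings by Lemma \ref{lem: crossing}. The graphs now meet only inside $D$, where each is a cone on a finite subset of $\p D$. The last assertion of that lemma gives:
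\begin{itemize}
\item[$(*)$] every component of the complement of $D\cup\Gamma_1\cup\Gamma_2$ meets the boundary of the page.
\end{itemize}

\textbf{Step 3: Separate the graphs in the disc.} Suppose that the points of $\Gamma_1$ on $\p D$ are not consecutive, and choose adjacent points, one from each graph. Let $D_0$ be a smaller disc. Isotope the cones so that these two strands cross once in $D\sm D_0$ and no other strands cross there.

By $(*)$, the two regions on either side of this crossing reach the boundary of the page. So there is an embedded proper arc, disjoint from $D_0$, which meets the graphs only at the crossing. Apply Lemma \ref{lem: crossing} to a thin rectangle around this arc. The crossing disappears, and the two points are exchanged on $\p D_0$. Property $(*)$ holds for $D_0$, because every complementary region which is affected contains one of the rectangles \eqref{eq: rectangles}.

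After finitely many exchanges the points of $\Gamma_1$ are consecutive, and the two cones can be made disjoint. The closure $\Pi$ of the complement of the two shadows then has the property that each of its components meets the boundary of the page.
\medskip

\textbf{Step 4: Conclusion.} Let $\S^\circ$ be the full page which has replaced $\S$, that is, $\S$ with the new bands attached. It has the same boundary and Euler characteristic as the final plumbing on $\S'$. So it is genus-minimizing, and $\p\S^\circ$ is Hopf equivalent to $\p\S$.

Since the shadows are disjoint, the vertical column over the top of $M_1$ runs up to $\S^\circ$ without meeting $M_2$. Likewise, the column under the bottom of $M_2$ runs down to $\S^\circ$ without meeting $M_1$. Absorbing these columns as collars, we get
$$M(\S^\circ)=(M_1\sqcup M_2)\cup(\Pi\t[0,1]).$$
This is a decomposition as in \eqref{eq: core}, so $M_1\sqcup M_2$ is a core of $\S^\circ$. Its marking is given by the open book we have constructed, hence is the original one. Tautness follows from (F1) and (F2).
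\end{proof}

\subsection{Proof of Theorem \ref{thm: links}} We use the following theorem of Kakimizu \cite{Kakimizu}; see \cite{PS} for disconnected surfaces. Any two genus-minimizing surfaces of a non-split link are joined by a finite sequence of such surfaces, each of which is isotopic to a horizontal surface in the complement of the previous one.

For a non-split link $L$ with genus-minimizing surface $\S$, let $\Phi(L)$ be the class of the marked core $M(\S)$. If $\S'$ is horizontal in $M(\S)$, then cutting $M(\S)$ along $\S'$ and cutting $M(\S')$ along $\S$ give the same submanifold. The markings also agree, since both come from the open book on a neighborhood of $\S\cup\S'$. By Kakimizu's theorem, $\Phi(L)$ is therefore independent of $\S$. By Lemma \ref{lem: invariance}, it depends only on the Hopf equivalence class of $L$.

Conversely, let $(W,\ss)$ be taut. By Proposition \ref{prop: main}(a), it is a marked core of a surface $\S$. By (F1) and (F2), $\S$ is genus-minimizing and $\p\S$ is non-split. Let $\Psi(W,\ss)$ be the Hopf equivalence class of $\p\S$. It is independent of $\S$ by Proposition \ref{prop: main}(b) and (F3). It is unchanged by cutting along a product disc, since this gives another marked core of $\S$. It is unchanged by cutting along a horizontal surface, by Proposition \ref{prop: horizontal}.

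Finally, $\Psi\Phi$ is the identity because $M(\S)$ is a core of $\S$. And $\Phi\Psi$ is the identity because every core of $\S$ is obtained from $M(\S)$ by cutting along product discs. \qed

\end{document}
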